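\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\g}{\mathfrak g}
\newcommand{\vac}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{$\;\;\;\;\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Commutants of affine vertex operator algebras of admissible level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple, finitely strongly generated vertex operator algebra of CFT type which contains a simple affine vertex operator algebra $L(k,0)$ of admissible level, and let $W$ be the commutant of $L(k,0)$ in $V$. We show that $W$ is finitely strongly generated, that $V$ is a finite direct sum of irreducible $L(k,0)\otimes W$-modules, and that the associated variety of $W$ is the fixed point set of the corresponding group in the associated variety of $V$. We deduce that $W$ is $C_2$-cofinite and rational whenever $V$ is itself affine of admissible level and the underlying Lie subalgebra has zero centralizer. This covers the diagonal cosets of an admissible and a positive integer level in all types, and the embedding of $B_4$ into $F_4$ at all levels $n-\frac72$, $n\in\N$.
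\end{abstract}

\section{Introduction}

The restriction of a module for an affine Lie algebra to an affine subalgebra is governed by the commutant, or coset, vertex operator algebra, which acts on the multiplicity spaces (cf. \cite{FZ,GKO}). At the non-integer admissible levels of Kac and Wakimoto \cite{KW1,KW2}, affine vertex operator algebras are neither rational nor $C_2$-cofinite. In examples, their branching rules nevertheless resemble those of rational vertex operator algebras.

One example is the embedding of $B_4$ into $F_4$. Per\v{s}e \cite{P2} showed that $L_F(n-\frac72,0)$ contains $L_B(n-\frac72,0)$ for every positive integer $n$, and that
\begin{equation}\label{rel.intro}
L_F(-\tfrac52,0)\cong L_B(-\tfrac52,0)\oplus L_B(-\tfrac52,\bar\omega_4).
\end{equation}
For $n=1$ he also obtained finite decompositions of all irreducible modules from the category $\mathcal O$. The central charges of the two algebras differ by
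\begin{equation}\label{rel.cn}
c_n=\frac{32(n-1)(2n-7)}{(2n+7)(2n+11)},
\end{equation}
so for $n\geq2$ the commutant is non-trivial. An analogue of (\ref{rel.intro}) then depends on finiteness properties of the commutant, for which no generators are given.

Another example is the diagonal embedding
\begin{equation}\label{rel.diag}
L(k+l,0)\subseteq L(k,0)\otimes L(l,0),
\end{equation}
with $k$ admissible and $l$ a positive integer. The modular properties of its branching functions \cite{KW3} suggest that the commutant is rational. For $l=1$ in types $A$, $D$, $E$, this follows from its identification with a principal $\mathcal W$-algebra \cite{ACL,Ar3}. Further families were identified in \cite{CL2}.

Less is known without such identifications. Creutzig and Linshaw \cite{CL1} proved strong finite generation for large classes of affine cosets, but at generic level. McRae \cite{Mc1} proved that the commutant of a strongly rational subalgebra, equal to its double commutant, in a strongly rational vertex operator algebra is rational if it is $C_2$-cofinite. For fixed points of finite groups, the corresponding finiteness problem was solved by Miyamoto \cite{Mi} in the solvable case, and by Riesen \cite{R} in general, using associated varieties.

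In this paper we treat all cosets by affine vertex operator algebras of admissible level. Let $V$ be simple, of CFT type and finitely strongly generated. Assume that a semisimple Lie algebra $\g\subseteq V_1$ generates a copy of $L(k,0)$ with $k$ admissible. Let $W$ be its commutant and $G$ the simply connected group of $\g$. We show that $W$ is finitely strongly generated, and that the associated varieties satisfy
\begin{equation}\label{rel.main}
X_W\cong (X_V)^G .
\end{equation}
We also show that $V$ is a finite direct sum of irreducible $L(k,0)\otimes W$-modules (Theorem \ref{t.main}). In particular, $W$ is quasi-lisse if $V$ is, and $W$ is $C_2$-cofinite exactly when $G$ fixes only the origin of $X_V$.

In the latter case we prove that $W$ is rational, provided that $V$ is self-contragredient and its grading-restricted generalized modules are completely reducible (Theorem \ref{t.rat}). Hence the commutant in (\ref{rel.diag}) is $C_2$-cofinite and rational for all $\g$, $k$ and $l$. So is the commutant of $L_B(n-\frac72,0)$ in $L_F(n-\frac72,0)$, and the finiteness of the branching rules in \cite{P2} extends to all $n$.

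The proof of (\ref{rel.main}) is analytic. A counterexample would give functionals on $V$ of arbitrarily large weight $N$. Such a functional, suitably normalized, has a correlation function of modulus at least $\frac12$ with only $O(\sqrt N)$ insertions. This is a quantitative counterpart of the spanning set of Gaberdiel and Neitzke \cite{GN}. We insert pairs of auxiliary fields, which play the role of a Pimsner--Popa basis \cite{PP}, and regroup all insertions into clusters that fuse to fields of $W$. The resulting function vanishes to order $N-o(N)$ when the clusters shrink, and the Schwarz lemma makes it exponentially small. The Knizhnik--Zamolodchikov equations show that the regrouping costs only a factor $e^{o(N)}$, which gives a contradiction. The passage from $C_2$-cofiniteness to rationality follows the method of \cite{Mc2} and uses \cite{Mc3,Mc4}.

\section{Vertex operator algebras of admissible level and their commutants}

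We collect here the notation and the known results that are used later.

\subsection{Associated varieties}

All vertex operator algebras are of CFT type, so $V=\bigoplus_{n\geq0}V_n$ and $V_0=\C\vac$. We write $Y(a,z)=\sum_m a_{(m)}z^{-m-1}$ and $a_+(z)=\sum_{m<0}a_{(m)}z^{-m-1}$. If $V$ is simple and $b\neq0$, then the vectors $a_{(m)}b$ span $V$, and $Y(a,z)b\neq0$ for $a\neq0$ (cf. \cite{LL}).

For a $V$-module $M$, let $C_2(M)$ be the span of the vectors $a_{(-2)}v$, and $C_1(M)$ the span of the vectors $a_{(-1)}v$ with $\wt a>0$. The quotient $R_V=V/C_2(V)$ is a graded Poisson algebra. Its reduced spectrum is the {\it associated variety} $X_V$ \cite{Ar1}, a cone with vertex $0$. We call $V$ {\it quasi-lisse} if $R_V$ is finitely generated and $X_V$ has finitely many symplectic leaves. We call $V$ {\it strongly rational} if it is simple, self-contragredient, $C_2$-cofinite and rational.

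A set $E$ of homogeneous vectors of positive weight {\it strongly generates} $V$ if $V$ is spanned by the {\it monomials}
\begin{equation}\label{rel.mon}
a^1_{(-s_1-1)}\cdots a^l_{(-s_l-1)}\vac,\qquad a^i\in E,\quad s_i\geq0 .
\end{equation}

\begin{prop}[\cite{L}]\label{p.Li}
{\rm(1)} $E$ strongly generates $V$ if and only if its image generates $R_V$. In that case $C_2(V)$ is spanned by the monomials with $\sum s_i>0$.

{\rm(2)} If $a^i\in V$, $v\in M$ and $\sum(m_i+1)<0$, then $a^1_{(m_1)}\cdots a^l_{(m_l)}v\in C_2(M)$.
\end{prop}

\subsection{Admissible levels and fusion categories}

Let $\g$ be a semisimple Lie algebra and $\hat\g_-=\g\otimes t^{-1}\C[t^{-1}]$. An {\it admissible level} $k$ is a choice of an admissible level, in the sense of \cite{KW1}, for each simple ideal. Positive integers are admissible. Denote by $V(\mu)$ the irreducible $\g$-module with highest weight $\mu$, and by $L(k,\mu)$ the irreducible $\hat\g$-module of level $k$ with top component $V(\mu)$.

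\begin{prop}[\cite{Ar2}]\label{p.Ar}
For admissible $k$, weak $L(k,0)$-modules from the category $\mathcal O$ are completely reducible, and there are finitely many irreducible ones.
\end{prop}

Let $\mathcal A$ be the category of finite direct sums of the $L(k,0)$-modules $L(k,\mu)$ with $\mu$ dominant integral.

\begin{prop}\label{p.fus}
With the tensor product of {\rm\cite{HLZ}}, $\mathcal A$ is a ribbon fusion category.
\end{prop}

The tensor structure is constructed in \cite{CHY}, and rigidity follows from \cite{EP} (see also \cite{Mc4}). For products of several simple factors, see \cite{CKM2}. We also need the following special case of the main theorem of \cite{CST}.

\begin{prop}[\cite{CST}]\label{p.CST}
If an algebra in a fusion category has no non-zero nilpotent ideal, then its category of modules is semisimple.
\end{prop}

\subsection{The commutant $W$ and the double commutant $U$}\label{subsec.setup}

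From now on, $V$ is a simple, finitely strongly generated vertex operator algebra, and $\g\subseteq V_1$ is a semisimple Lie subalgebra which generates a vertex subalgebra isomorphic to $L(k,0)$, with $k$ admissible. The simply connected group $G$ of $\g$ acts on $V$ and on $X_V$.

Let $\omega'$ be the Segal--Sugawara vector and $\omega''=\omega-\omega'$. Since $\g=[\g,\g]$, we have $L(1)\g=0$. So $\omega'$ and $\omega''$ are commuting Virasoro vectors, whose modes we denote by $L'(n)$ and $L''(n)$. The commutant of $L(k,0)$ is $W=\ker L'(-1)$, and the commutant of $W$ is $U=\ker L''(-1)$. Their conformal vectors are $\omega''$ and $\omega'$ (cf. \cite{FZ}).

By Proposition \ref{p.Ar}, $V$ is a direct sum of irreducible objects of $\mathcal A$. Hence $V=\bigoplus_wV^{[w]}$, where the $L''(0)$-eigenspace $V^{[w]}$ is an object of $\mathcal A$, and $w$ is bounded below. Fix a positive integer $d$ such that all conformal weights in $\mathcal A$, and therefore all $w$, lie in $\frac1d\Z$. Note that $U\subseteq V^{[0]}$.

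\begin{lem}
The category $\mathcal C$ of $U$-modules that lie in $\mathcal A$ is a ribbon fusion category with the tensor product of {\rm\cite{HLZ}}.
\end{lem}
\pf By \cite{HKL,CKM1}, $U$ is a commutative algebra in $\mathcal A$, and $\mathcal C$ is its tensor category of local modules. The algebra $U$ is connected, since $U\cap W=\C\vac$. A product of non-zero ideals of $U$ is non-zero, because $V$ is simple. By Proposition \ref{p.CST}, $U$ is an \'etale algebra, so its local modules form a fusion category \cite[Section 3]{DMNO}. \epf

For $M\in\mathcal C$ put $W(M)=\Hom_U(M,V)$. This is a $W$-module with finite-dimensional weight spaces $\Hom_U(M,V^{[w]})$. We have $W(U)=W$ and
\begin{equation}\label{rel.dec}
V\cong\bigoplus_S S\otimes W(S),
\end{equation}
where $S$ runs through the irreducible objects of $\mathcal C$.

Let $\mathcal Y$ denote the canonical intertwining operator into a tensor product $M\boxtimes M'$ in $\mathcal C$. Let $f\in W(M)$ and $f'\in W(M')$ be homogeneous. The $V^{[w]}$-component of $Y(fv,x)f'v'$, multiplied by $x^{\wt f+\wt f'-w}$, is an intertwining operator for $U$. So there are unique elements $f*_wf'\in W(M\boxtimes M')$ of weight $w$ such that
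\begin{equation}\label{rel.star}
Y(fv,x)f'v'=\sum_w x^{w-\wt f-\wt f'}(f*_wf')\big(\mathcal Y(v,x)v'\big).
\end{equation}

\begin{lem}\label{l.fixed}
The fixed point set $(X_V)^G$ is the common zero set of the elements of $\g$ on $X_V$. The restriction map $R_W\to\C[(X_V)^G]$ is surjective.
\end{lem}
\pf Let $Q$ be the reduced coordinate ring of that zero set. It is a quotient of
\[
V/\hat\g_-V\cong\bigoplus_\mu V(\mu)\otimes\Hom_{\hat\g}(L(k,\mu),V),
\]
in which finitely many $\mu$ occur. The powers of a highest weight vector of $Q$ of weight $\mu\neq0$ would be highest weight vectors of all weights $j\mu$. So $G$ acts trivially on $Q$, and $Q$ is the image of the summand with $\mu=0$, which is $W$. Conversely, a fixed point of $X_V$ defines an invariant linear form on $\g$, which must be zero. \epf

\section{Correlation functions for $U$ and $W$}

In this section we split correlation functions of $V$ into a factor for $U$ and a factor for $W$, and estimate the first one.

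In all estimates, $N$ is a large integer and the number of points is at most $N$. The modules, morphisms and vectors attached to individual points are taken from finite sets fixed in advance. Implied constants depend on these sets, but not on $N$ or on the number of points. Points are {\it $\delta$-separated} if their mutual distances are at least $\delta$.

\subsection{Correlation functions for $U$}

For $M\in\mathcal C$, let $M^\circ$ be the subspace annihilated by $\g\otimes t\C[t]$. It is finite-dimensional, and $M=M^\circ\oplus\hat\g_-M$. Let $\pi:M\to M^\circ$ be the projection. For a morphism $h:M_1\boxtimes\cdots\boxtimes M_n\to Z$ in $\mathcal C$ and $z_1>\dots>z_n>0$, put
\[
\psi_h(z)(v_1,\dots,v_n)=\pi h\big(\mathcal Y(v_1,z_1)\cdots\mathcal Y(v_n,z_n)\vac\big)\in Z^\circ .
\]
For $a\in\g$ and $s\geq0$ we have the Ward identity
\begin{equation}\label{rel.Ward}
\psi_h(\dots,a_{(-s-1)}v_i,\dots)=\sum_{j\neq i}\sum_{r\geq0}\binom{-r-1}{s}\frac{\psi_h(\dots,a_{(r)}v_j,\dots)}{(z_i-z_j)^{r+s+1}} .
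\end{equation}
So $\psi_h(z)$ is determined by its restriction to $\bigotimes M_i^\circ$. This restriction satisfies the Knizhnik--Zamolodchikov equations
\begin{equation}\label{rel.KZ}
\partial_{z_i}\psi_h=\psi_h\circ\sum_{j\neq i}\frac{\Omega_{ij}}{z_i-z_j},
\end{equation}
where $\Omega$ is the Casimir tensor, divided by $k+h^\vee$ on each simple ideal. Hence $\psi_h$ extends to the universal cover of the space of $n$ distinct points in $\C$. The map $h\mapsto\psi_h(z)$ is injective for every $z$, since a solution of (\ref{rel.KZ}) which vanishes at one point is zero.

For points lying in order on a simple polygonal arc, we fix the branches by deforming the half-line into the arc. Put $x=z_i-z_{i+1}$, and let $z'$ be $z$ with $z_i$ omitted. Associativity of intertwining operators gives, for small $x$,
\begin{equation}\label{rel.OPE}
\psi_h(z)(\dots,v_i,v_{i+1},\dots)=\psi'_h(z')(\dots,\mathcal Y(v_i,x)v_{i+1},\dots).
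\end{equation}
Here $\psi'_h$ is defined by the same $h$, with $M_i\boxtimes M_{i+1}$ regarded as one module.

Fix Hermitian norms on the spaces $M^\circ$, and let $\|\psi_h(z)\|$ be the operator norm on $\bigotimes M_i^\circ$. We shall use two simple estimates.

\begin{itemize}
\item[(E1)] Let the points be $N^{-O(1)}$-separated. If $l$ of the spaces $M_i^\circ$ are enlarged to include all vectors up to a fixed weight, the norm grows by a factor at most $N^{O(l)}$. Indeed, $O(l)$ applications of (\ref{rel.Ward}) are needed, and each has $O(n)$ terms.
\item[(E2)] Along a path, $\|\psi_h\|$ changes by a factor at most $e^{O(L)}$ in either direction, where $L=\sum_{i<j}\int|d\log(z_i-z_j)|$. This is Gronwall's inequality for (\ref{rel.KZ}). We call $L$ the {\it cost} of the path.
\end{itemize}

\begin{lem}\label{l.fuse}
If $z'$ is $N^{-10}$-separated and $|x|=N^{-13}$, then
\[
N^{-O(1)}\|\psi'_h(z')\|\leq\|\psi_h(z)\|\leq N^{O(1)}\|\psi'_h(z')\|.
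\]
\end{lem}
\pf The space $(M_i\boxtimes M_{i+1})^\circ$ lies in the span of finitely many coefficients of series $\mathcal Y(v,x)v'$. We extract these coefficients from (\ref{rel.OPE}) by integrating $d$ times around the circle $|x|=N^{-13}$. This path has bounded cost, so (E1) and (E2) give the first inequality.

For the second, write $\psi_h=\sum_r\psi_rx^r$ on $\bigotimes M_j^\circ$, with $r\in\frac1d\Z$ bounded below. For bounded $r$, relation (\ref{rel.OPE}) and (E1) give $\|\psi_r\|\leq N^{O(1)}\|\psi'_h\|$. Equation (\ref{rel.KZ}) gives
\[
\psi_r\circ(r-\Omega_{i,i+1})=\sum_{l\geq1}\psi_{r-l}\circ\Omega^{(l)},\qquad
\Omega^{(l)}=-\sum_{j\neq i,i+1}\frac{\Omega_{ij}}{(z_j-z_{i+1})^l},
\]
and $\|\Omega^{(l)}\|\leq N^{12l}$. Thus $\|\psi_r\|\leq\sum_lN^{12l}\|\psi_{r-l}\|$ for $r>\|\Omega_{i,i+1}\|+1$. By induction, $\|\psi_r\|\leq N^{O(1)}(2N^{12})^r\|\psi'_h\|$ for all $r$. Now sum the series. \epf

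\subsection{Correlation functions for $W$}

Let $Z\in\mathcal C$, and let $\chi:V\to Z$ be a $U$-homomorphism which vanishes on all but one of the spaces $V^{[w]}$. Matrix coefficients of products of vertex operators of $V$ are regarded as rational functions.

\begin{lem}\label{l.Phi}
For homogeneous $f_i\in W(M_i)$ there is a unique multivalued holomorphic function $\Phi(z)=\Phi(f_1,\dots,f_n;z)$, with values in $\Hom(M_1\boxtimes\cdots\boxtimes M_n,Z)$, such that
\begin{equation}\label{rel.Phi}
\pi\chi\big(Y(f_1v_1,z_1)\cdots Y(f_nv_n,z_n)\vac\big)=\psi_{\Phi(z)}(z)(v_1,\dots,v_n).
\end{equation}
For $x=z_i-z_{i+1}$ it has the expansion
\begin{equation}\label{rel.PhiOPE}
\Phi(\dots,f_i,f_{i+1},\dots;z)=\sum_wx^{w-\wt f_i-\wt f_{i+1}}\Phi(\dots,f_i*_wf_{i+1},\dots;z'),
\end{equation}
valid on every punctured disc about $z_{i+1}$ that contains no other point of $z'$.
\end{lem}
\pf For $n=1$ take $\Phi=\chi\circ e^{z_1L''(-1)}f_1$, using $\pi L'(-1)=0$. Let $n>1$. By (\ref{rel.star}), (\ref{rel.OPE}) and induction, the right side of (\ref{rel.PhiOPE}) solves (\ref{rel.Phi}) as a formal series in $x^{1/d}$. Relation (\ref{rel.Phi}) is a linear system of full column rank for the finitely many coordinates of $\Phi$, and its coefficients are convergent series. By Cramer's rule the formal solution converges.

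So the system is solvable on an open set. Solvability is expressed by the vanishing of minors, and therefore holds everywhere. The solution is unique and holomorphic because $h\mapsto\psi_h(z)$ is injective for all $z$. Finally, (\ref{rel.PhiOPE}) is a Laurent expansion in $x^{1/d}$, so it holds on the whole punctured disc. \epf

By uniqueness, $\Phi$ is natural in each $M_i$, and an insertion $f_i=\vac\in W(U)$ may be omitted. If $f_1,\dots,f_{n-1}\in W$ and $z_n=0$, then
\begin{equation}\label{rel.PhiW}
\Phi(f_1,\dots,f_n;z)=\chi\circ\big(Y(f_1,z_1)\cdots Y(f_{n-1},z_{n-1})f_n\big).
\end{equation}

\section{Complete reducibility of $V$ as a $W$-module}

In this section we show that the $W$-modules $W(M)$ are completely reducible. We use this to realize the evaluation morphisms of $\mathcal C$ as products of fields.

\begin{prop}\label{p.cr}
For every $M\in\mathcal C$, the $W$-module $W(M)$ is completely reducible. In particular, $W$ is simple.
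\end{prop}
\pf Fix $w\geq0$ and put $T=\bigoplus_{w'\leq w}V^{[w']}$. Let $\iota_{w'}$ be the inclusion of $V^{[w']}$ into $V$, and $p_{w'}$ the projection onto it. For $M'\in\mathcal C$, homogeneous $f\in W(M')$ and $w_1,w_2\leq w$, the morphism $f*_{w_1}\iota_{w_2}$ gives a morphism $M'\boxtimes T\to T$. Equivalently, it gives a morphism from $M'$ to the algebra $T\boxtimes T^*$. Let $D$ be the sum of the images of all these morphisms.

We claim that $D$ is a subalgebra. It contains the unit, as one sees from $f=\vac$. Consider $\Phi(f,f',\iota_{w_3};z_1,z_2,0)$ for $\chi=p_{w_1}$. Its two iterated expansions (\ref{rel.PhiOPE}) have the coefficients
\[
f*_{w_1}(f'*_{w_2}\iota_{w_3})\qquad\mbox{and}\qquad(f*_{w'}f')*_{w_1}\iota_{w_3},
\]
where $w_2$ and $w'$ vary. Each family spans the same space as the values of $\Phi$. So the first family lies in the span of the second, which proves the claim.

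A $D$-submodule of $T$ is stable under all operators $p_{w_1}a_{(m)}p_{w_2}$ with $a\in V$ and $w_1,w_2\leq w$. Since $V$ is simple, it is $0$ or $T$. Hence $IT=T$ for every non-zero ideal $I$ of $D$, and $I$ is not nilpotent. By Proposition \ref{p.CST}, the algebra $D_0=\Hom_U(U,D)\cong\End_D(D)$ is semisimple. Since $\mathcal C$ is semisimple, $D_0$ is the span of the operators $p_{w_1}c_{(m)}p_{w_2}$ with $c\in W$.

Let $K$ be a submodule of $W(M)$, and truncate both at weight $w$. The $D_0$-linear projections of the truncated module onto the truncated submodule form a non-empty finite-dimensional affine space. As $w$ grows, these spaces form an inverse system. Its limit is non-empty, because decreasing chains of affine subspaces stabilize. An element of the limit is a $W$-linear projection onto $K$. \epf

\begin{lem}\label{l.ev}
Let $S\in\mathcal C$ be irreducible with $W(S)\neq0$. There are finitely many pairs of homogeneous elements $g\in W(S^*)$, $g'\in W(S)$ such that
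\[
\sum g*_0g'=\ev_S:S^*\boxtimes S\to U\subseteq V .
\]
\end{lem}
\pf The span $K$ of all $g*_wg'$ is a $W$-submodule of $W(S^*\boxtimes S)$, by the commutator formula. Choose $j:U\to S^*\boxtimes S$ with $\ev_S\circ j=1$. Composition with $j$ is a $W$-homomorphism $K\to W$.

Take a homogeneous $g'\neq0$. Since $V$ is simple, $\vac$ lies in the sum of the images of the morphisms $g*_0g'$, where $g\in W(S')$ and $S'$ is irreducible. The $U$-isotypic component of $V^{[0]}$ is $U$, and $U$ occurs in $S'\boxtimes S$ only for $S'\cong S^*$. So the image of $K\to W$ contains $\vac$, and the map is surjective.

By Proposition \ref{p.cr} it has a section. The image $e\in K$ of $\vac$ has weight $0$ and satisfies $L''(-1)e=0$. Thus $e$ takes values in $U$. Since $e\circ j=1$, we get $e=\ev_S$. \epf

\section{Functionals of large conformal weight}\label{sect.large}

In this section we show that certain functionals of weight at most $N$ are detected by correlation functions with $O(\sqrt N)$ insertions.

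Fix a finite strong generating set $E$ of $V$, and a subset $E_0\subseteq E$ whose only common zero on $X_V$ is $0$. A {\it word} is an expression $v=a^1_{(m_1)}\cdots a^l_{(m_l)}\vac$ with $a^i\in E$ and $m_i\in\Z$. Its {\it size} is $p(v)=\sum\wt a^i$. Its {\it intermediate weights} are the weights of its terminal segments, including $v$ itself.

\begin{lem}\label{l.str}
There is a constant $\gamma\geq1$ such that the following holds for $R_0=N^\gamma$. Let a word of size $p$ have some $m_i\geq0$ and all intermediate weights at most $N$. Then it equals a combination $\sum c_vv$ of monomials of size less than $p$, with $\sum|c_v|R_0^{p(v)}\leq R_0^p$.
\end{lem}
\pf Fix a homogeneous $b\in V$. We first show that a mode of $b$, between spaces of weight at most $N$, is a combination of products of modes of generators with the following properties. The products have size at most $\wt b$ and pass only through weights at most $N$, and the moduli of the coefficients add up to $N^{O(1)}$.

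We may assume $b=a_{(r)}b'$, with $a\in E$ of weight $h$ and $r<0$. Use induction on $\wt b$ and the identity
\[
\sum_{i\geq0}\binom hi(a_{(r+i)}b')_{(h+j-i)}=\sum_{i\geq0}(-1)^i\binom ri\big(a_{(h+r-i)}b'_{(j+i)}-(-1)^rb'_{(j+r-i)}a_{(h+i)}\big).
\]
Here $a_{(h+r-i)}$ does not lower the weight, $a_{(h+i)}$ lowers it, and only $i\leq N$ contribute on the right. The assertion follows.

Now commute the rightmost non-negative mode of the given word to the vacuum. This produces at most $N$ commutators $[a_{(m)},a'_{(m')}]=\sum_i\binom mi(a_{(i)}a')_{(m+m'-i)}$, with $m=O(N)$. Apply the first assertion to the finitely many vectors $a_{(i)}a'$. We obtain a combination of words of size at most $p-1$, with intermediate weights at most $N$. The moduli of the coefficients add up to at most $N^\gamma$, for a constant $\gamma$. The lemma follows by induction on $p$. \epf

Consider a non-empty finite set of non-zero functionals $\phi$ on $V$. Assume that each is supported on one space $V_j$ with $0<j\leq N$, and that
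\begin{equation}\label{rel.kill}
\phi(u_{(m)}V)=0\qquad\mbox{for }u\in E_0,\ m<0 .
\end{equation}
For $a^i\in E$ and $v_i\in V$ put
\[
P(z)=\phi\big(a^1_+(z_1)\cdots a^n_+(z_n)\vac\big),\qquad
F(v_1,\dots,v_n;z)=\phi\big(Y(v_1,z_1)\cdots Y(v_n,z_n)\vac\big).
\]
The function $P$ is a homogeneous polynomial of degree at most $N$. It vanishes unless $p=\sum\wt a^i\leq N$. Put $R_1=N^{15}$ and $R=R_0R_1$. We multiply all $\phi$ by a common scalar so that
\begin{equation}\label{rel.norm}
\max R^{-p}|P(z)|=1 .
\end{equation}
The maximum is over all $\phi$, all sequences $a^1,\dots,a^n$ and all $|z_i|\leq1$. For a monomial $v$, put $\kappa(v)=R_0^{p(v)}R_1^{\wt v}$.

\begin{lem}\label{l.Wick}
Let $v_1,\dots,v_n$ be monomials of total weight at most $N$ and total size $p$. Let $z$ be $N^{-10}$-separated, with $|z_i|\leq1$. Then
\[
|F(v_1,\dots,v_n;z)|\leq2\prod\kappa(v_i).
\]
If all modes in the $v_i$ are $(-1)$-modes, then $|F-P|\leq R^p/N$. Here $P$ is formed from the generators occurring in $v_1,\dots,v_n$, in this order, and those of $v_i$ are evaluated at $z_i$.
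\end{lem}
\pf Replace $\phi$ by $\phi'=\phi\circ b^1_+(\zeta_1)\cdots b^l_+(\zeta_l)$, where $b^j\in E$ and $|\zeta_j|\leq1$. We prove the bound
\[
(1+N^{-3})^p\,R^{\sum\wt b^j}\prod\kappa(v_i)
\]
by induction on $p$. For $p=0$ it follows from (\ref{rel.norm}). Otherwise omit the vacuum insertions, and write $v_1=a_{(-s-1)}v'$. Then $\kappa(v_1)=R^{\wt a}R_1^s\kappa(v')$, and
\begin{align*}
F={}&\frac1{s!}\,\partial_\zeta^s\,\phi'\big(a_+(\zeta)Y(v',z_1)Y(v_2,z_2)\cdots\vac\big)\Big|_{\zeta=z_1}\\
&+\sum_{i>1}\sum_{r\geq0}\binom{-r-1}{s}\frac{F(v',\dots,a_{(r)}v_i,\dots;z)}{(z_1-z_i)^{r+s+1}} .
\end{align*}
In the first term we differentiate a polynomial of degree at most $N$, which is bounded on the unit disc by induction. By Bernstein's inequality the derivative costs at most $N^s\leq R_1^s$.

By Lemma \ref{l.str}, $a_{(r)}v_i=\sum c_vv$, where $p(v)<p(v_i)+\wt a$ and $\sum|c_v|\kappa(v)\leq R^{\wt a}R_1^{-r-1}\kappa(v_i)$. Moreover,
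\[
N\sum_{r\geq0}2^{r+s}N^{10(r+s+1)}R_1^{-r-1}\leq N^{-3}R_1^s .
\]
So the second term is at most $N^{-3}$ times our bound for the first, which completes the induction. If $s=0$ at every step, the successive first terms lead to $P$. There are at most $N$ second terms, each at most $2N^{-3}R^p$. \epf

\begin{prop}\label{p.short}
For large $N$, the normalization {\rm(\ref{rel.norm})} implies the following.

{\rm(1)} Let $n=o(N)$, let the $v_i$ belong to a fixed finite set of homogeneous vectors, and let $z$ be $N^{-9}$-separated with $|z_i|\leq\rho$, where $1\leq\rho\leq2$. Then $|F(v_1,\dots,v_n;z)|\leq N^{O(n)}\rho^N$.

{\rm(2)} There are a functional $\phi$, generators $a^1,\dots,a^n\in E$ with $1\leq n=O(\sqrt N)$, and $N^{-5}$-separated points $z_i$ on the unit circle, such that $|F(a^1,\dots,a^n;z)|\geq\frac12$.
\end{prop}
\pf Claim (1) follows from Lemma \ref{l.Wick}, since $F$ is homogeneous of degree at most $N$.

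For (2), choose $P$ and $z$ which attain the maximum (\ref{rel.norm}), with all $|z_i|=1$. By Bernstein's inequality, moving each point of a configuration in the unit disc by at most $N^{-3}$ changes $P$ by at most $R^p/N$. Such a move can make the configuration $N^{-5}$-separated, and can keep points of the circle on the circle. The required inequality now follows from Lemma \ref{l.Wick}, and it remains to bound $n$.

Choose $\nu$ such that the $\nu$-th power of each $a\in E$ lies in the ideal of $R_V$ generated by $E_0$. We claim that
\begin{equation}\label{rel.wheel}
|P(z')|=O(R^p/N)
\end{equation}
whenever all $|z'_i|\leq1$, and $\nu$ points which carry the same generator $a$ coincide.

Since $F$ is symmetric, small moves and Lemma \ref{l.Wick} show that reordering the factors changes $P$ by $O(R^p/N)$. So we may assume that these $\nu$ factors come first, and that the points are otherwise separated. Then $P(z')=F((a_{(-1)})^\nu\vac,\dots)+O(R^p/N)$. By Proposition \ref{p.Li}, $(a_{(-1)})^\nu\vac$ is a fixed combination of monomials (\ref{rel.mon}) of two kinds. Those of the first kind have $\sum s_i>0$, and contribute $O(R^p/R_0)$. Those of the second kind have $\sum s_i=0$ and begin with an element of $E_0$. They contribute $O(R^p/N)$, by (\ref{rel.kill}) and Lemma \ref{l.Wick}. This proves (\ref{rel.wheel}).

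At the maximum point $z$, the numbers $\mu_i=z_i\partial_iP/P$ are real and non-negative, and $\sum\mu_i\leq N$. Put $q=\lfloor n/(\nu|E|)\rfloor$ and $\ell=6\pi/q$. We may assume that $\ell<1$. Some generator occurs at least $q\nu$ times. From its positions form $q$ disjoint groups of $\nu$ points that are consecutive on the circle. By averaging, one group $I$ lies on an arc of length at most $\ell$ and satisfies $\sum_{i\in I}\mu_i\leq3N/q$.

Put $c=(1-\ell)z_{i_0}$ for some $i_0\in I$. For $i\in I$, let $\tau_i$ be the automorphism of the unit disc with $\tau_i(0)=c$ and $\tau_i(1)=z_i$. Then $|\tau_i'(1)|=|z_i-c|^2/(1-|c|^2)\leq4\ell$. Substitute $\tau_i(\zeta)$ for $z_i$ in $P$, for all $i\in I$, and divide by $P(z)$. We get a holomorphic function $\varphi(\zeta)$ on the closed unit disc with
\[
|\varphi|\leq1,\qquad\varphi(1)=1,\qquad\varphi'(1)=\sum_{i\in I}\mu_i|\tau_i'(1)|\leq72\pi N/q^2 .
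\]
By (\ref{rel.wheel}), $|\varphi(0)|\leq\frac12$. The Schwarz--Pick lemma gives $\varphi'(1)\geq\frac{1-|\varphi(0)|}{1+|\varphi(0)|}\geq\frac13$. Hence $q^2\leq216\pi N$. \epf

\section{The associated variety of $W$}

In this section we prove the main theorem. We begin with a version of the three circles theorem whose constants do not depend on the number of variables.

\begin{lem}\label{l.prop}
Let $\mathcal M$ be a connected covering space of a domain in $\C^2$. Let $\mathcal U\subseteq\mathcal M$ be open and non-empty, and let $\mathcal K\subseteq\mathcal M$ be compact. There are a compact set $\mathcal K'$ and $\vartheta\in(0,1)$ such that, for all $r$ and all holomorphic $H$ on $\mathcal M^r$,
\[
\sup_{\mathcal K^r}|H|\leq\Big(\sup_{\mathcal U^r}|H|\Big)^{\vartheta}\Big(\sup_{(\mathcal K')^r}|H|\Big)^{1-\vartheta}.
\]
\end{lem}
\pf For a closed ball $B\subseteq\mathcal M$, let $tB$ be the concentric ball with radius multiplied by $t$. The three circles theorem on complex lines through the centre gives
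\[
\Big(\sup_{\prod\frac12B^i}|H|\Big)^2\leq\sup_{\prod\frac14B^i}|H|\cdot\sup_{\prod B^i}|H|
\]
for any balls $B^1,\dots,B^r$. There are finitely many chains of balls $B_1,\dots,B_L$, with $\frac14B_1\subseteq\mathcal U$ and $\frac14B_{j+1}\subseteq\frac12B_j$, such that the balls $\frac12B_L$ cover $\mathcal K$. By repeating balls, we give all chains the same length $L$. Let $\mathcal K'$ be the union of all these balls. Choose a chain for each of the $r$ factors and apply the inequality $L$ times. This gives $\vartheta=2^{-L}$. \epf

\begin{prop}\label{p.key}
Let $u^1,\dots,u^r\in W$ be homogeneous of positive weight, and assume that their only common zero on $(X_V)^G$ is $0$. Then, for every irreducible $Z\in\mathcal C$, the subspace $C_2(W(Z))+\sum_iu^i_{(-1)}W(Z)$ has finite codimension in $W(Z)$.
\end{prop}
\pf Assume the contrary. For arbitrarily large $w$, there is then a non-zero functional $\xi$ on $W(Z)$ which is supported in weight $w$ and annihilates this subspace. Using (\ref{rel.dec}), define $\chi:V\to Z$ as $1\otimes\xi$ on $Z\otimes W(Z)$, and as zero on the other summands.

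Let $E_0$ consist of the $u^i$ and a basis of $\g$. By Lemma \ref{l.fixed}, its only common zero on $X_V$ is $0$. Extend $E_0$ to a finite strong generating set $E$. We choose its elements of the form $fv$, with $f\in W(M)$ and $v\in M$ homogeneous and $M$ irreducible. Let $N$ be the sum of $w$ and the largest weight of $Z^\circ$. The coordinates of $\pi\chi$ in a homogeneous basis of $Z^\circ$ are functionals as in Section \ref{sect.large}. We normalize $\xi$ by (\ref{rel.norm}).

\medskip\noindent{\it Step 1. A polygon through the insertions.}
Take the points from Proposition \ref{p.short}(2), in their order on the circle. Join consecutive points by arcs, and join the last point to $0$ by a radius. Bisect each arc and the radius, and keep bisecting the two end pieces of each until they are shorter than $4N^{-6}$. Then bisect pieces longer than $N^{-1/2}$ until none is left.

The division points are the vertices $z_1,\dots,z_n=0$ of a simple polygonal arc $\Gamma$. Its edges $e_j=z_{j+1}-z_j$ satisfy
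\[
N^{-6}\leq|e_j|\leq N^{-1/2},\qquad\tfrac13\leq|e_j|/|e_{j+1}|\leq3 .
\]
We have $n=O(\sqrt N\log N)$, and hence $N^{O(n)}=e^{o(N)}$. The part of $\Gamma$ in any disc of radius $t$ has length $O(t)$. So, uniformly in $y\in\C$,
\begin{equation}\label{rel.log}
\int_\Gamma\frac{|dx|}{|x-y|+N^{-13}}=O(\log N).
\end{equation}
Let $\Delta$ be the open rhombus with vertices $0$, $1$ and $\frac12\pm\frac i{10}$. The radius meets the circle at a right angle. For large $N$, the rhombi $z_j+e_j\Delta$ are therefore pairwise disjoint and contain no vertex. The discs of radius $|e_j|/12$ about the $z_j$ are also pairwise disjoint, where $e_n=e_{n-1}$.

Place the vacuum at every new vertex. Each $z_j$ now carries a vector $f_jv_j$ with $f_j\in W(M_j)$. Put $h=\Phi(f_1,\dots,f_n;z)$. By Proposition \ref{p.short}(2), relation (\ref{rel.Phi}) and (E1), we have $\|\psi_h(z)\|\geq e^{-o(N)}$.

\medskip\noindent{\it Step 2. Choice of intermediate modules.}
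Fix in advance a decomposition of each product of two irreducible objects into irreducible summands. Put $S_0=U$ and $S_1=M_1$, and let $\alpha_1:S_1\to S_0\boxtimes M_1$ be the unit isomorphism. Suppose that the first point is at $z_{j-1}$ and carries the irreducible module $S_{j-1}$. Move it along $\Gamma$ to distance $N^{-13}$ from $z_j$, and fuse the two points by Lemma \ref{l.fuse}. Then restrict to the summand $\alpha_j:S_j\to S_{j-1}\boxtimes M_j$ on which the norm is largest.

By (\ref{rel.log}), all these moves together cost $O(n\log N)$. So the norm decreases in total by a factor at most $N^{O(n)}$. Let $\alpha:S_n\to M_1\boxtimes\cdots\boxtimes M_n$ be the composite of the $\alpha_j$. We conclude that $S_n=Z$, and that the scalar $h\circ\alpha\in\End(Z)=\C$ satisfies
\begin{equation}\label{rel.lower}
|h\circ\alpha|\geq e^{-o(N)} .
\end{equation}
Moreover, $W(S_j)\neq0$ for all $j$. Otherwise, fusing the first $j$ points by (\ref{rel.PhiOPE}) and using naturality, we would get $\Phi\circ\alpha=0$ identically.

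\medskip\noindent{\it Step 3. Cutting the edges.}
Put $\beta_n=\alpha_n$, and for $j<n$ put
\[
\beta_j=(\alpha_j\boxtimes1)\circ\mathrm{coev}_{S_j}:U\to S_{j-1}\boxtimes M_j\boxtimes S_j^* .
\]
Let $\beta=\beta_1\boxtimes\cdots\boxtimes\beta_n$. By rigidity, applying $\ev_{S_j}$ to every adjacent pair $S_j^*\boxtimes S_j$ turns $\beta$ into $\alpha$.

For each $j<n$, choose one of the pairs $g_j\in W(S_j^*)$, $g_j'\in W(S_j)$ from Lemma \ref{l.ev}. Insert it at the points $y_j=z_j+\sigma_je_j$ and $y_j'=z_j+\sigma_j'e_j$. Define the scalar function
\[
H=\Phi(f_1,g_1,g_1',f_2,\dots,g_{n-1},g_{n-1}',f_n;\,z_1,y_1,y_1',z_2,\dots,z_n)\circ\beta .
\]
The vertices stay fixed, and the branch is chosen at the base position $\sigma_j=\frac13$, $\sigma_j'=\frac23$. The function $H$ is holomorphic on $\mathcal M^{n-1}$, where $\mathcal M$ is the universal cover of $\{(\sigma,\sigma')\in\Delta^2\mid\sigma\neq\sigma'\}$.

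Take the coefficient of $\prod_j(y_j-y_j')^{-\wt g_j-\wt g_j'}$ in $H$, and sum over the $e^{O(n)}$ choices of pairs. By (\ref{rel.PhiOPE}), Lemma \ref{l.ev} and naturality, the result is $h\circ\alpha$. These coefficients are Cauchy integrals over $\mathcal K^{n-1}$, where $\mathcal K\subseteq\mathcal M$ is the lift of the circle $\sigma'=\frac12$, $|\sigma-\frac12|=\frac1{20}$, traversed $d$ times. So (\ref{rel.lower}) implies, for some choice of pairs,
\begin{equation}\label{rel.lowerH}
\sup_{\mathcal K^{n-1}}|H|\geq e^{-o(N)} .
\end{equation}

\medskip\noindent{\it Step 4. An upper bound.}
Fix $\Lambda\geq1$, and move the auxiliary points from the base position during unit time. Assume that $y_j$ and $y_j'$ have speed at most $\Lambda|e_j|$, and stay at distance at least $|e_j|/\Lambda$ from all other points. We claim that, uniformly over such motions,
\begin{equation}\label{rel.upper}
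|H|\leq e^{o(N)}
\end{equation}
at the final configuration.

Let $\tilde h$ be the value of $\Phi$ there, so that $H=\tilde h\circ\beta$. All points lie in a disc of radius $1+O(N^{-1/2})$. By (\ref{rel.Phi}) and Proposition \ref{p.short}(1), $\|\psi_{\tilde h}\|\leq e^{o(N)}$ at the final configuration.

Keep $\tilde h$ fixed and reverse the motion. If $x$ lies on the $j$-th edge and $y\neq y_j$ is a point of the configuration, then $|x-y|+|e_j|=O(|y_j-y|)$. The same holds for $y_j'$. By (\ref{rel.log}), the motion has cost $O(n\log N)$. So $\|\psi_{\tilde h}\|\leq e^{o(N)}$ at the base position.

Now, for $j=1,\dots,n$ in turn, slide $y'_{j-1}$ along $\Gamma$ towards $z_j$ and fuse them by Lemma \ref{l.fuse}. Slide the resulting point towards $y_j$ and fuse again. (One of these steps is absent for $j=1$ and for $j=n$.) Compose with $\beta_j$, and for $j<n$ evaluate on $\vac\in U$, which removes the point. The total cost is again $O(n\log N)$. At the end only $\tilde h\circ\beta$ is left, which proves (\ref{rel.upper}).

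In particular, (\ref{rel.upper}) holds on $(\mathcal K')^{n-1}$ for any fixed compact $\mathcal K'\subseteq\mathcal M$.

\medskip\noindent{\it Step 5. Shrinking the clusters.}
Put $x_j=y_j-z_j$ and $x_j'=y'_{j-1}-z_j$. Consider the region in which the points $y_j$, $y'_{j-1}$ lie in the punctured disc of radius $|e_j|/12$ about $z_j$, and $|x_j'/x_j|<\frac12$ for $1<j<n$. It is a product of punctured discs in the coordinates $x_j$, $x_j'/x_j$ and $x_n'$.

Use (\ref{rel.PhiOPE}) to fuse $g'_{j-1}$ with $f_j$, and then the result with $g_j$. After composition with $\beta_j$, the $j$-th cluster becomes a series in homogeneous vectors $c_j$. Here $c_j\in W$ for $j<n$, and $c_n\in W(Z)$. By (\ref{rel.PhiW}), each term of $H$ is the product of
\[
\xi\big(Y(c_1,y_1)\cdots Y(c_{n-1},y_{n-1})c_n\big)
\]
and a monomial in the $x_j$, $x_j'$ of total degree $\sum\wt c_j-w_0$. Here $w_0=O(n)$ is the total weight of all $f_j$, $g_j$ and $g_j'$.

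Since $\xi$ annihilates $C_2(W(Z))$, Proposition \ref{p.Li}(2) shows that such a term vanishes unless $\sum\wt c_j\in w+\Z_{\geq0}$. Expanding in $y_j=z_j+x_j$ only raises the degree by integers. The iterated series so obtained is the Laurent expansion of $H$ on a finite cover of our product of punctured discs. All its terms have total degree in $w-w_0+\Z_{\geq0}$.

Let $\mathcal U\subseteq\mathcal M$ be a small fixed neighbourhood of $(10^{-2},1-10^{-3})$, on the sheet of the base position. For a point of $\mathcal U^{n-1}$, the function
\[
\eta\mapsto\eta^{w_0-w}H(\eta x,\eta x')
\]
is then holomorphic for $|\eta|\leq2$. The configurations with $|\eta|=2$ are reached by motions as in Step 4, with a fixed $\Lambda$. The maximum principle and (\ref{rel.upper}) give
\[
\sup_{\mathcal U^{n-1}}|H|\leq2^{w_0-w}e^{o(N)}=2^{-N+o(N)} .
\]
The sets $\mathcal M$, $\mathcal U$ and $\mathcal K$ do not depend on $N$. Lemma \ref{l.prop} and Step 4 now give $\sup_{\mathcal K^{n-1}}|H|\leq2^{-\vartheta N+o(N)}$. For large $N$ this contradicts (\ref{rel.lowerH}). \epf

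\begin{thm}\label{t.main}
Let $V$ be a simple, finitely strongly generated vertex operator algebra of CFT type. Let $\g\subseteq V_1$ be a semisimple Lie subalgebra which generates $L(k,0)$ with $k$ admissible, and let $W$ be the commutant. Then:

{\rm(1)} $W$ is simple and finitely strongly generated.

{\rm(2)} The morphism $X_V\to X_W$ restricts to an isomorphism $(X_V)^G\cong X_W$ of reduced varieties.

{\rm(3)} $V$ is a finite direct sum of modules $L(k,\mu)\otimes M$, where $M$ is an irreducible $C_1$-cofinite $W$-module.
\end{thm}
\pf By Lemma \ref{l.fixed}, there are $u^1,\dots,u^r$ as in Proposition \ref{p.key}. Taking $Z=U$, we see that $R_W/(u^1,\dots,u^r)$ is finite-dimensional. Since $R_W$ is graded, it is finitely generated. Claim (1) now follows from Propositions \ref{p.Li} and \ref{p.cr}.

By Lemma \ref{l.fixed}, $(X_V)^G\to X_W$ is a closed embedding. Suppose that $x\in X_W$ is not in its image. Choose a homogeneous $b\in R_W$ of positive degree which vanishes on the image but not at $x$. For suitable scalars $\lambda_i$, the homogeneous elements
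\[
(u^i)^{\wt b}-\lambda_i\,b^{\wt u^i}
\]
vanish at $x$. Their lifts to $W$ again satisfy the assumption of Proposition \ref{p.key}. So their only common zero on $X_W$ is $0$, a contradiction. This proves (2).

By Proposition \ref{p.key}, each $W(S)$ is $C_1$-cofinite, and hence finitely generated. It is completely reducible by Proposition \ref{p.cr}. Claim (3) follows from (\ref{rel.dec}). \epf

\begin{coro}\label{c.lisse}
$W$ is $C_2$-cofinite if and only if $(X_V)^G=\{0\}$. If $V$ is quasi-lisse, then so is $W$.
\end{coro}
\pf The first claim is immediate. The connected group $G$ preserves each symplectic leaf $\mathcal L$ of $X_V$. Since $G$ is reductive, $\mathcal L^G$ is a smooth symplectic subvariety, and restriction of invariant functions to it preserves the Poisson bracket. So the components of the sets $\mathcal L^G$ are the symplectic leaves of $X_W$. \epf

\begin{rem}
Claim {\rm(2)} fails at irrational levels. For $\g=\mathfrak{sl}_2$, $l=1$ and irrational $k$, the commutant in {\rm(\ref{rel.diag})} is a universal Virasoro vertex operator algebra. So $X_W$ is a line, while $(X_V)^G=\{0\}$. The proof uses in an essential way that the modules $S_j$ range over a finite set.
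\end{rem}

\section{Rationality of $W$}

In this section we assume that $W$ is $C_2$-cofinite and that $V$ is self-contragredient. Then $L(1)V_1=0$, so $W$ and $U$ are self-contragredient as well. Let $\mathcal W$ be the category of grading-restricted generalized $W$-modules. We use the following results.

\begin{prop}\label{p.McRae}
{\rm(1) (\cite{Mc4})} For a simple, self-contragredient, $C_2$-cofinite $W$ of CFT type, $\mathcal W$ is a rigid braided tensor category.

{\rm(2) (\cite{Mc3})} Let $U$ and $W$ be mutual commutants in a simple vertex operator algebra $V=\bigoplus_SS\otimes W(S)$, where we keep only the non-zero summands. Assume that the $S$ are distinct irreducible objects of a semisimple ribbon category of $U$-modules, and that the $W(S)$ are completely reducible objects of a braided tensor category of $W$-modules. Then the $W(S)$ are irreducible and distinct. The two families span tensor subcategories, and $S\mapsto W(S)^*$ extends to a braid-reversing tensor equivalence between them.

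{\rm(3) (\cite{KO,Mc2})} Let $V$ be a simple conformal extension which lies in a rigid braided tensor category $\mathcal D$ of modules. Assume that $V$ contains the unit object as a direct summand and has non-zero dimension. Then every $V$-module in $\mathcal D$ has a natural $V$-linear projection onto its maximal local submodule.
\end{prop}

\begin{thm}\label{t.rat}
In the situation of Theorem {\rm\ref{t.main}}, assume that $(X_V)^G=\{0\}$, that $V$ is self-contragredient, and that every grading-restricted generalized $V$-module is completely reducible. Then $W$ is strongly rational.
\end{thm}
\pf By Theorem \ref{t.main} and Corollary \ref{c.lisse}, $W$ is simple and $C_2$-cofinite. By Proposition \ref{p.McRae}(1) and \cite{CKM2}, the Deligne product $\mathcal D$ of $\mathcal C$ and $\mathcal W$ is a rigid braided tensor category of $U\otimes W$-modules. The algebra $V$ lies in $\mathcal D$, and its local modules are grading-restricted generalized $V$-modules \cite{HKL,CKM1}. Decomposition (\ref{rel.dec}) gives a projection $\varepsilon:V\to U\otimes W$.

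By Proposition \ref{p.cr}, Proposition \ref{p.McRae}(2) applies. The twists of $S$ and $W(S)$ are inverse to each other, since $V$ has integer weights. So $\dim W(S)=\dim S$ for $W(S)\neq0$. Hence $\dim_{\mathcal D}V=\sum_{W(S)\neq0}(\dim S)^2$ is the global dimension of a fusion category, which is non-zero \cite{ENO}.

Let $M\to U\otimes W$ be a surjection in $\mathcal D$. It induces a surjection of $V$-modules $V\boxtimes M\to V$. By Proposition \ref{p.McRae}(3), the maximal local submodule of $V\boxtimes M$ still maps onto $V$. That submodule is completely reducible, so there is a section $s:V\to V\boxtimes M$. The restriction of $(\varepsilon\boxtimes1)\circ s$ to $U\otimes W$ splits the original surjection.

Thus the unit of $\mathcal D$ is projective. By rigidity every object is projective, so $\mathcal W$ is semisimple. For a $C_2$-cofinite vertex operator algebra this is equivalent to rationality (cf. \cite{Mc1}). \epf

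\section{Embeddings of affine vertex operator algebras of admissible level}

In this section we take $V$ to be affine, and return to the two examples from the introduction.

\begin{thm}\label{t.aff}
Let $V$ be the simple affine vertex operator algebra of a semisimple Lie algebra $\mathfrak l$ at an admissible level. Let $\g\subseteq\mathfrak l$ be a semisimple subalgebra which generates $L(k,0)$ with $k$ admissible, and let $W$ be the commutant.

{\rm(1)} If the centralizer of $\g$ in $\mathfrak l$ is zero, then $W$ is strongly rational.

{\rm(2)} If $\g$ contains the Cartan subalgebra of $\mathfrak l$, then every irreducible weak $V$-module from the category $\mathcal O$ is a finite direct sum of modules $L(k,\mu)\otimes M$, where $M$ is an irreducible $W$-module.
\end{thm}
\pf The variety $X_V$ is a closed $G$-stable subset of $\mathfrak l^*$. In case (1) we have $(\mathfrak l^*)^G=0$. The algebra $V$ is self-contragredient, and its grading-restricted generalized modules are completely reducible by Proposition \ref{p.Ar}. So Theorem \ref{t.rat} applies.

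In case (2) the centralizer is again zero. Choose the positive roots of $\g$ among those of $\mathfrak l$. Each vector of the given module generates a $\hat\g$-module from the category $\mathcal O$. By Proposition \ref{p.Ar}, the module is a finite sum $\bigoplus_\mu L(k,\mu)\otimes M_\mu$, where $M_\mu$ is the space of singular vectors of weight $\mu$. The Cartan subalgebras coincide, so the conformal weight spaces of $M_\mu$ are finite-dimensional, and its conformal weights are bounded below. By (1), $M_\mu$ is a finite direct sum of irreducible $W$-modules. \epf

\begin{coro}
Let $\g$ be any simple Lie algebra, $k$ an admissible level and $l$ a positive integer. The commutant of $L(k+l,0)$ in $L(k,0)\otimes L(l,0)$ is strongly rational.
\end{coro}
\pf The tensor product of an admissible and an integrable highest weight module is a direct sum of admissible modules \cite{KW2,KW3}. So the diagonal copy of $\g$ generates $L(k+l,0)$, and $k+l$ is admissible. The diagonal has zero centralizer in $\g\oplus\g$. \epf

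\begin{coro}
For every positive integer $n$, the commutant $W_n$ of $L_B(n-\frac72,0)$ in $L_F(n-\frac72,0)$ is strongly rational, of central charge {\rm(\ref{rel.cn})}. Every irreducible weak $L_F(n-\frac72,0)$-module from the category $\mathcal O$ is a finite direct sum of irreducible weak $L_B(n-\frac72,0)\otimes W_n$-modules.
\end{coro}
\pf The level $n-\frac72$ is admissible for $B_4^{(1)}$ by \cite{P1} and for $F_4^{(1)}$ by \cite{P2}. By \cite[Section 4]{P2}, the subalgebra of type $B_4$ generates $L_B(n-\frac72,0)$. Both Lie algebras have rank $4$, so Theorem \ref{t.aff} applies. The central charge is $\frac{52k}{k+9}-\frac{36k}{k+7}$ at $k=n-\frac72$. \epf

\begin{thebibliography}{DMNO}

\bibitem[ACL]{ACL}
T. Arakawa, T. Creutzig and A. R. Linshaw, $W$-algebras as coset vertex algebras, {\it Invent. Math.} {\bf 218} (2019), 145--195.

\bibitem[Ar1]{Ar1}
T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, {\it Math. Z.} {\bf 270} (2012), 559--575.

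\bibitem[Ar2]{Ar2}
T. Arakawa, Rationality of admissible affine vertex algebras in the category $\mathcal O$, {\it Duke Math. J.} {\bf 165} (2016), 67--93.

\bibitem[Ar3]{Ar3}
T. Arakawa, Rationality of $W$-algebras: principal nilpotent cases, {\it Ann. of Math.} {\bf 182} (2015), 565--604.

\bibitem[CHY]{CHY}
T. Creutzig, Y.-Z. Huang and J. Yang, Braided tensor categories of admissible modules for affine Lie algebras, {\it Comm. Math. Phys.} {\bf 362} (2018), 827--854.

\bibitem[CKM1]{CKM1}
T. Creutzig, S. Kanade and R. McRae, Tensor categories for vertex operator superalgebra extensions, {\it Mem. Amer. Math. Soc.} {\bf 295}, 2024.

\bibitem[CKM2]{CKM2}
T. Creutzig, S. Kanade and R. McRae, Gluing vertex algebras, {\it Adv. Math.} {\bf 396} (2022), 108174.

\bibitem[CL1]{CL1}
T. Creutzig and A. R. Linshaw, Cosets of affine vertex algebras inside larger structures, {\it J. Algebra} {\bf 517} (2019), 396--438.

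\bibitem[CL2]{CL2}
T. Creutzig and A. R. Linshaw, Trialities of orthosymplectic $\mathcal W$-algebras, {\it Adv. Math.} {\bf 409} (2022), 108678.

\bibitem[CST]{CST}
K. Coulembier, M. Stroi\'nski and D. Tubbenhauer, Simple algebras and exact module categories, arXiv:2501.06629.

\bibitem[DMNO]{DMNO}
A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, The Witt group of non-degenerate braided fusion categories, {\it J. Reine Angew. Math.} {\bf 677} (2013), 135--177.

\bibitem[ENO]{ENO}
P. Etingof, D. Nikshych and V. Ostrik, On fusion categories, {\it Ann. of Math.} {\bf 162} (2005), 581--642.

\bibitem[EP]{EP}
P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate growth in braided categories, arXiv:2412.17681.

\bibitem[FZ]{FZ}
I. Frenkel and Y.-C. Zhu, Vertex operator algebras associated to representations of affine and Virasoro algebras, {\it Duke Math. J.} {\bf 66} (1992), 123--168.

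\bibitem[GKO]{GKO}
P. Goddard, A. Kent and D. Olive, Virasoro algebras and coset space models, {\it Phys. Lett. B} {\bf 152} (1985), 88--92.

\bibitem[GN]{GN}
M. R. Gaberdiel and A. Neitzke, Rationality, quasirationality and finite $W$-algebras, {\it Comm. Math. Phys.} {\bf 238} (2003), 305--331.

\bibitem[HKL]{HKL}
Y.-Z. Huang, A. Kirillov, Jr. and J. Lepowsky, Braided tensor categories and extensions of vertex operator algebras, {\it Comm. Math. Phys.} {\bf 337} (2015), 1143--1159.

\bibitem[HLZ]{HLZ}
Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory, I--VIII, arXiv:1012.4193 and sequels.

\bibitem[KO]{KO}
A. Kirillov, Jr. and V. Ostrik, On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories, {\it Adv. Math.} {\bf 171} (2002), 183--227.

\bibitem[KW1]{KW1}
V. Kac and M. Wakimoto, Modular invariant representations of infinite dimensional Lie algebras and superalgebras, {\it Proc. Natl. Acad. Sci. USA} {\bf 85} (1988), 4956--4960.

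\bibitem[KW2]{KW2}
V. Kac and M. Wakimoto, Classification of modular invariant representations of affine algebras, in {\it Infinite Dimensional Lie Algebras and Groups}, Advanced Series in Math. Phys. {\bf 7}, World Scientific, Teaneck NJ, 1989.

\bibitem[KW3]{KW3}
V. Kac and M. Wakimoto, Branching functions for winding subalgebras and tensor products, {\it Acta Appl. Math.} {\bf 21} (1990), 3--39.

\bibitem[L]{L}
H. Li, Abelianizing vertex algebras, {\it Comm. Math. Phys.} {\bf 259} (2005), 391--411.

\bibitem[LL]{LL}
J. Lepowsky and H. Li, {\it Introduction to vertex operator algebras and their representations}, Progress in Math. {\bf 227}, Birkh\"auser, Boston, 2004.

\bibitem[Mc1]{Mc1}
R. McRae, On rationality for $C_2$-cofinite vertex operator algebras, arXiv:2108.01898.

\bibitem[Mc2]{Mc2}
R. McRae, On semisimplicity of module categories for finite non-zero index vertex operator subalgebras, {\it Lett. Math. Phys.} {\bf 112} (2022), 25.

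\bibitem[Mc3]{Mc3}
R. McRae, A general mirror equivalence theorem for coset vertex operator algebras, {\it Sci. China Math.} {\bf 67} (2024), 2237--2282.

\bibitem[Mc4]{Mc4}
R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

\bibitem[Mi]{Mi}
M. Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, {\it Comm. Math. Phys.} {\bf 335} (2015), 1279--1286.

\bibitem[P1]{P1}
O. Per\v{s}e, Vertex operator algebras associated to type $B$ affine Lie algebras on admissible half-integer levels, {\it J. Algebra} {\bf 307} (2007), 215--248.

\bibitem[P2]{P2}
O. Per\v{s}e, Vertex operator algebra analogue of embedding of $B_4$ into $F_4$, {\it J. Pure Appl. Algebra} {\bf 211} (2007), 702--720.

\bibitem[PP]{PP}
M. Pimsner and S. Popa, Entropy and index for subfactors, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 19} (1986), 57--106.

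\bibitem[R]{R}
A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

\end{thebibliography}

\end{document}
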